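\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\finp}{\hfill$\Box$\par\medskip}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title{Global strong solutions with large velocity for planar compressible flow with constant kinematic viscosity, up to the shallow water exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the barotropic Navier--Stokes equations on the two-dimensional torus with viscous force $\nu\rho\D u$ and pressure $a\rho^{\gamma}$, a system for which no energy inequality is available. For $1<\gamma<2$, which is the whole range where the mass is subcritical, we prove that all smooth data give rise to global smooth solutions. The critical exponent $\gamma=2$ is the shallow water system with Laplacian viscosity. There we obtain global smooth solutions for arbitrary initial velocities, with vorticity, when the mass is below a threshold which depends on the data only through the $L^{1}$ norm of the vorticity. Both results come from a regularity criterion valid for every $\gamma>1$: a singularity requires the concentration of a definite amount of enthalpy at a point. The proof shows that the velocity potential obeys the Hopf--Lax formula up to an error which is bounded uniformly over all small scales and all Galilean frames.
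\end{abstract}

\section{Introduction}
A barotropic fluid with constant kinematic viscosity $\nu>0$ is governed by the system:
\begin{equation}
\begin{cases}
\begin{aligned}
&\p_{t}\rho+\dv(\rho u)=0,\\
&\p_{t}(\rho u)+\dv(\rho u\otimes u)-\nu\rho\D u+\n P(\rho)=0,\\
&(\rho,u)_{|t=0}=(\rho_{0},u_{0}).
\end{aligned}
\end{cases}
\label{sys}
\end{equation}
The unknowns are the density $\rho\geq0$ and the velocity $u\in\R^{2}$. The pressure is $P(\rho)=a\rho^{\gamma}$ with $a>0$ and $\gamma>1$, and $x$ belongs to $\T^{2}=\R^{2}/\Z^{2}$. For $\gamma=2$ and $a=g/2$ this is the shallow water system with Laplacian eddy viscosity, $\rho$ being the depth. In terms of the enthalpy
$$h=\frac{a\gamma}{\gamma-1}\,\rho^{\gamma-1},$$
which equals $g\rho$ for shallow water, the system reads:
\begin{equation}
\begin{cases}
\begin{aligned}
&\p_{t}h+u\cdot\n h+(\gamma-1)h\dv u=0,\\
&\p_{t}u+u\cdot\n u-\nu\D u+\n h=0,\\
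&(h,u)_{|t=0}=(h_{0},u_{0}).
\end{aligned}
\end{cases}
\label{sysh}
\end{equation}
The two forms are equivalent for positive densities. Vacuum is allowed below, and the velocity equation of (\ref{sysh}) is then imposed everywhere.

We study the global regularity problem for large data. Its particular difficulty is that the viscous term of (\ref{sys}) need not dissipate the energy (see Gent \cite{Ge}):
$$\frac{d}{dt}\int\Big(\frac12\rho|u|^{2}+\frac{P(\rho)}{\gamma-1}\Big)dx+\nu\int\rho|\n u|^{2}dx=-\frac{\nu}{2}\int\n\rho\cdot\n|u|^{2}dx.$$
For shallow water there is a second identity,
$$\frac{d}{dt}\int\Big(\frac12|u|^{2}+g\rho\ln\rho\Big)dx+\nu\int|\n u|^{2}dx=\frac12\int|u|^{2}\dv u\,dx,$$
whose right-hand side can be absorbed as long as $\|u\|_{L^{2}}$ is small compared with $\nu$. On this basis Orenga \cite{Or} constructed global weak solutions for small data; see also \cite{CO}, and \cite{BP} and \cite[Chapter 8]{Li} for related shallow water models. Li, Pan and Zhu \cite{LPZ} obtained local classical solutions in the plane for large data with vacuum. We know of no published global result for general large data, even for weak solutions.

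More is known for viscous terms which dissipate the energy. With a stress proportional to $\rho$, global classical solutions near equilibrium are due to Kloeden \cite{Kl} and Sundbye \cite{Su}. Bresch and Desjardins \cite{BD} found an additional entropy which leads to global weak solutions, and large axisymmetric classical solutions were recently obtained by Huang, Lei and Meng \cite{HLM}. Without symmetry, the model result is that of Vaigant and Kazhikhov \cite{VK} for constant shear viscosity and bulk viscosity $\rho^{\beta}$, $\beta>3$. It was extended to $\beta>4/3$ in \cite{HL} and to $\beta=1$ in \cite{FHL,LLY}. All these large data results start from the energy inequality.

The scaling of (\ref{sysh}) indicates what may be expected without it. The equations are invariant under
\begin{equation}
(h(t,x),u(t,x))\longrightarrow(l^{2}h(l^{2}t,lx),\,lu(l^{2}t,lx)),\qquad l>0,
\label{scaling}
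\end{equation}
and in dimension two so are the $L^{1}$ norms of $h$ and of the vorticity $\omega=\p_{1}u_{2}-\p_{2}u_{1}$. The norm $\|\omega\|_{L^{1}}$ does not increase in time. Conservation of mass bounds $h$ in $L^{1/(\gamma-1)}$, which is subcritical for $\gamma<2$ and critical for shallow water. These are the only global a priori bounds that we use. Neither of them says anything about the irrotational part of the velocity.

That part is therefore treated by a different method. We write $u=\n\phi+\n^{\perp}\D^{-1}\omega$ and compare $\phi$ with the solution of the inviscid equation $\p_{t}\phi+\frac12|\n\phi|^{2}=0$, given by the Hopf--Lax formula. If the speed is of order $R$ during a unit of time, the terms of this formula are of order $R^{2}$. We show that viscosity, vorticity and a non-concentrated pressure change it only by $O(R^{3/2})$. Since the Hopf--Lax evolution does not increase Lipschitz constants, this leads to a bound on the velocity.

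\begin{definition}
We set $\Gamma=1+\nu^{-1}\|\curl u_{0}\|_{L^{1}(\T^{2})}$, and we denote by $\bar u(t)$ the mean of $u(t)$ over $\T^{2}$.
\end{definition}
Our main result is the following.

\begin{theorem}
\label{theo1}
There is an absolute constant $c>0$ with the following property. Let $h_{0},u_{0}\in C^{\infty}(\T^{2})$ with $h_{0}\geq0$, and assume that either
\begin{enumerate}
\item $1<\gamma<2$, or
\item $\gamma=2$ and $\displaystyle\int_{\T^{2}}h_{0}\,dx\leq c\,\nu^{2}\,\Gamma^{-44}$.
\end{enumerate}
Then (\ref{sysh}) has a unique solution $(h,u)\in C^{\infty}([0,\infty)\times\T^{2})$, and
\begin{equation}
\sup_{t\geq0}\big(\|h(t)\|_{L^{\infty}}+\|u(t)-\bar u(t)\|_{L^{\infty}}\big)<\infty.
\label{unif}
\end{equation}
If $\rho_{0}>0$, the density stays positive and $(\rho,u)$ is a smooth solution of (\ref{sys}).
\end{theorem}

\begin{remark}
The first case involves no smallness and no symmetry. It settles the global regularity problem on $\T^{2}$ in the whole mass-subcritical range $1<\gamma<2$.
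\end{remark}

\begin{remark}
In the second case the condition is invariant under (\ref{scaling}). It does not involve the maximum of the depth or the irrotational part of $u_{0}$, and the vorticity enters only through its $L^{1}$ norm, which may be large. We have not tried to optimize the exponent $44$.
\end{remark}

For the remaining data and pressure laws we identify the only way in which a solution can break down.

\begin{theorem}
\label{theo2}
For every $\gamma>1$ there is $c_{\gamma}>0$ with the following property. Let $h_{0}\geq0$ and $u_{0}$ be smooth, and assume that the maximal smooth solution of (\ref{sysh}) has a finite lifespan $T^{*}$. Then, for every $r>0$,
$$\limsup_{t\to T^{*}}\ \sup_{x}\int_{B(x,r)}h(t,y)\,dy\ \geq\ c_{\gamma}\,\nu^{2}\,\Gamma^{-44}.$$
\end{theorem}

\begin{corollary}
\label{cor1}
For every $\gamma>1$, a smooth solution can be continued as long as its potential energy $\int\rho^{\gamma}dx$ stays bounded. For $\gamma=2$ a bound on $\int\rho\ln(1+\rho)\,dx$ is enough.
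\end{corollary}

\begin{remark}
Theorem \ref{theo2} assumes nothing on the velocity or on the rate of blow-up. We do not decide whether concentration can actually occur. Global regularity thus remains open for $\gamma=2$ with large mass, and for $\gamma>2$.
\end{remark}

\begin{remark}
At the critical exponent it is not enough to estimate the errors in the Hopf--Lax formula by the maximal speed, because they accumulate over an unbounded number of scales. We use the formula only at points where $\phi$ is touched from below by a paraboloid, and in the frame moving with the slope of that paraboloid. There the relative speed is controlled by the opening of the paraboloid alone (proposition \ref{prop:contact}).
\end{remark}

\begin{remark}
Several tools are borrowed. Testing a viscous Hamilton--Jacobi equation against a Fokker--Planck equation is the adjoint method of Evans \cite{Ev}; see Cirant and Goffi \cite{CG} for its use with rough right-hand sides. Bounding the density by adding a velocity potential to $\ln\rho$ is the effective flux argument of \cite{VK,Li}. Rescaling at the maximum of a weighted quantity is a standard device in the spirit of \cite{PQS}.
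\end{remark}

The paper is organized as follows. Section \ref{section2} introduces the velocity potential and collects the properties of the Hopf--Lax operator that we need. In section \ref{section3} we prove the estimates at a single scale, by means of a linear equation with convection. Section \ref{section4} contains the proofs of theorems \ref{theo1} and \ref{theo2} and of corollary \ref{cor1}. The local theory is given in the appendix.

\section{Velocity potential and Hopf--Lax operator}
\label{section2}
Replacing $(t,u,h)$ by $(\nu t,u/\nu,h/\nu^{2})$, we assume from now on that $\nu=1$. We write $\alpha=\gamma-1$, $v^{\perp}=(-v_{2},v_{1})$ and $B_{r}=B(0,r)$. Except in the appendix, $C$ denotes a constant depending at most on $\gamma$, and $A\lesssim B$ means $A\leq CB$. Periodic functions are regarded as functions on $\R^{2}$.

\subsection{Flows and changes of frame}
Since $u\cdot\n u=\frac12\n|u|^{2}+\omega u^{\perp}$, the vorticity of a smooth solution satisfies $\p_{t}\omega+\dv(\omega u)=\D\omega$. Hence
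\begin{equation}
\|\omega(t)\|_{L^{1}(\T^{2})}\leq\Gamma\qquad\mbox{and}\qquad\bar u'(t)=-\int_{\T^{2}}\omega\,(u-\bar u)^{\perp}dx.
\label{vort}
\end{equation}
For $L>0$ let $\T_{L}=\R^{2}/L\Z^{2}$ and $d(x)=\operatorname{dist}(x,L\Z^{2})$. Let $K_{L}$ be the kernel of $\n^{\perp}\D^{-1}$ on $\T_{L}$. By scaling,
\begin{equation}
|K_{L}(x)|\leq\frac{C}{d(x)}
\label{kernel}
\end{equation}
with $C$ independent of $L$.

\begin{definition}
A \emph{flow of period $L$} is a smooth triple $(h,u,\phi)$, with $h\geq0$ and $u$ periodic under $L\Z^{2}$, such that
\begin{align}
&\p_{t}h+u\cdot\n h+\alpha h\dv u=0,\label{eqh}\\
&\p_{t}u+u\cdot\n u-\D u+\n h=b(t),\qquad b(t)=L^{-2}\int_{\T_{L}}\omega u^{\perp}dx,\label{equ}\\
&u=\n\phi+\int_{\T_{L}}K_{L}(x-y)\,\omega(y)\,dy,\label{hodge}\\
&\p_{t}\phi+\frac12|u|^{2}+h-\dv u=\int_{\T_{L}}K_{L}(x-y)\cdot u(y)\,\omega(y)\,dy.\label{eqphi}
\end{align}
\end{definition}

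Every smooth solution of (\ref{sysh}) yields a flow of period $1$ with periodic $\phi$. Indeed, translate the solution by $\int_{0}^{t}\bar u$ and subtract $\bar u(t)$ from the velocity. The new velocity has mean zero, and (\ref{vort}) gives (\ref{equ}). Then $\phi=\D^{-1}\dv u$ satisfies (\ref{hodge}). Applying $\D^{-1}\dv$ to (\ref{equ}) gives (\ref{eqphi}), once a suitable function of time is added to $\phi$.

For any flow $\D\phi=\dv u$, and (\ref{hodge}), (\ref{eqphi}) imply
\begin{equation}
\begin{aligned}
&\p_{t}\phi+u\cdot\n\phi-\D\phi=\frac12|u|^{2}-h-{\cal C},\\
&{\cal C}(x)=\int_{\T_{L}}K_{L}(x-y)\cdot\big(u(x)-u(y)\big)\,\omega(y)\,dy.
\end{aligned}
\label{action}
\end{equation}

\begin{definition}
Let $\tau>0$, $k\in\R^{2}$ and $\Phi(t,x)=(t_{0}+\tau t,\,x_{0}+\tau tk+\sqrt\tau\,x)$. The flow \emph{seen in the frame $(t_{0},x_{0},k,\tau)$} is
$$\tilde h=\tau\,h\circ\Phi,\qquad\tilde u=\sqrt\tau\,(u\circ\Phi-k),\qquad\tilde\phi=\phi\circ\Phi-\sqrt\tau\,k\cdot x-\frac\tau2|k|^{2}t.$$
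\end{definition}
Direct substitution, together with $\int_{\T_{L}}\omega=0$, shows that this is a flow of period $L/\sqrt\tau$. The $L^{1}$ norm of the vorticity over a period is unchanged. The integral of $\tilde h$ over a unit ball equals the integral of $h$ over a ball of radius $\sqrt\tau$.

We also need a local version of the potential. Fix a smooth radial probability density $\eta$ supported in $B_{1}$, and let $G=\frac1{2\pi}(\ln|\cdot|-\eta*\ln|\cdot|)$. Then $G$ vanishes outside $B_{1}$, $|\n G(x)|\leq(2\pi|x|)^{-1}$, and $\D G*f=f-\eta*f$. Therefore
\begin{equation}
\chi:=\phi-\eta*\phi=G*\dv u,\qquad|\chi(t,x)|\leq\sup_{B(x,1)}|u(t,\cdot)|.
\label{chi}
\end{equation}

\subsection{The Hopf--Lax operator and first properties}
\begin{definition}
For a Lipschitz function $f$ on $\R^{2}$ and $\tau>0$ we set
$$Q_{\tau}f(x)=\min_{y\in\R^{2}}\Big(f(y)+\frac{|x-y|^{2}}{2\tau}\Big),\qquad Q_{0}f=f.$$
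We denote by $S_{\tau}f(x)$ the largest value of $|x-y|/\tau$ among the minimizers $y$. A pair $(y,k)$ is a \emph{$\tau$-contact} of $f$ if
$$f(y+z)\geq f(y)+k\cdot z-\frac{|z|^{2}}{2\tau}\qquad\mbox{for all }z\in\R^{2}.$$
\end{definition}
A $\tau$-contact is also a $\tau'$-contact for every $\tau'\leq\tau$.

\begin{proposition}
\label{prop:HL}
Let $f,g$ be Lipschitz functions.
\begin{enumerate}
\item $Q_{\tau+s}=Q_{\tau}Q_{s}$, and $0\leq Q_{\tau}f-Q_{\tau+s}f\leq\frac s2\|\n f\|_{L^{\infty}}^{2}$.
\item A point $y$ is a minimizer for $Q_{\tau}f(x)$ if and only if $(y,k)$, with $k=(x-y)/\tau$, is a $\tau$-contact of $f$. In that case
\begin{equation}
Q_{\tau}f(x+z)\leq Q_{\tau}f(x)+k\cdot z+\frac{|z|^{2}}{2\tau}\qquad\mbox{for all }z.
\label{super}
\end{equation}
The function $Q_{\tau}f$ is Lipschitz and $|\n Q_{\tau}f|\leq S_{\tau}f$ almost everywhere.
\item If $\|Q_{\tau}f-Q_{\tau'}g\|_{L^{\infty}}\leq Z$ with $Z>0$, then
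$$S_{\tau}f(x)\leq\sup_{|x'-x|\leq2\sqrt{Z\tau}}S_{\tau'}g(x')+2\sqrt{Z/\tau}.$$
\end{enumerate}
\end{proposition}
{\bf Proof:} The first two items are classical (see \cite{CS}); (\ref{super}) is obtained by using $y$ as a competitor at $x+z$. For the third one, call $\Lambda$ the supremum and let $r=2\sqrt{Z\tau}$. If $k\ne0$, inequality (\ref{super}) with $z=-rk/|k|$ gives $|k|r\leq\Lambda r+2Z+r^{2}/(2\tau)$, which is the claim. \finp

The next lemma shows that, if the Hopf--Lax formula holds up to a bounded error, one contact controls the slopes at all smaller scales.

\begin{lemma}
\label{lem:slope}
There is an absolute constant $C_{0}\geq1$ with the following property. Let $T\geq0$ and $Z>0$. Let $\phi(t)$, $-\frac12\leq t\leq T$, be Lipschitz functions such that
\begin{equation}
\|Q_{\tau}\phi(t)-Q_{\tau+s}\phi(t-s)\|_{L^{\infty}}\leq Z
\label{hypZ}
\end{equation}
whenever $0\leq s\leq\tau\leq1$ and $t-s,\,t\in[-\frac12,T]$. Assume that $(0,0)$ is a $1$-contact of $\phi(0)$. Then, for $t\in[-\frac12,T]$ and $\tau>0$ with $-\frac14\leq t+\tau\leq\frac12$,
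$$S_{\tau}\phi(t)(x)\leq C_{0}\big(\sqrt{Z/\tau}+|x|\big)\qquad\mbox{for all }x\in\R^{2}.$$
\end{lemma}
{\bf Proof:} We may assume $\phi(0,0)=0$, so that $\phi(0,y)\geq-|y|^{2}/2$. Then $Q_{1/2}\phi(0)$ vanishes at the origin and is at least $-|x|^{2}$. By (\ref{hypZ}), the function $f=Q_{1}\phi(-\frac12)$ satisfies
$$f(0)\leq Z\qquad\mbox{and}\qquad f(x)\geq-Z-|x|^{2}.$$
Let $y_{1}$ be a minimizer for $f(0)$. Then $\phi(-\frac12,y_{1})\leq Z$, and (\ref{super}) with $z=y_{1}/3$ gives $|y_{1}|^{2}\leq12Z$. For $\bar\tau\in[\frac14,1]$ we deduce
$$-Z-|x|^{2}\leq f(x)\leq Q_{\bar\tau}\phi(-\tfrac12)(x)\leq Z+2|x-y_{1}|^{2}.$$
Using (\ref{super}) with $z$ opposite to $k$ and $|z|=\sqrt Z+|x|$, we obtain
\begin{equation}
S_{\bar\tau}\phi(-\tfrac12)(x)\leq C(\sqrt Z+|x|)
\label{start}
\end{equation}
with an absolute constant.

Now let $t,\tau$ be as in the statement and take $\bar\tau=t+\tau+\frac12$. This number lies in $[\frac14,1]$ and is at least $\tau$. Set $\tau_{j}=\min(2^{j}\tau,\bar\tau)$ and $t_{j}=t+\tau-\tau_{j}$, and stop at the first index $m$ with $\tau_{m}=\bar\tau$, so that $t_{m}=-\frac12$. By (\ref{hypZ}), $Q_{\tau_{j}}\phi(t_{j})$ and $Q_{\tau_{j+1}}\phi(t_{j+1})$ differ by at most $Z$. We apply the third item of proposition \ref{prop:HL} for $j=0,\dots,m-1$. Since
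$$\sum_{j<m}2\sqrt{Z\tau_{j}}\leq7\sqrt Z\qquad\mbox{and}\qquad\sum_{j<m}2\sqrt{Z/\tau_{j}}\leq7\sqrt{Z/\tau},$$
estimate (\ref{start}) yields $S_{\tau}\phi(t)(x)\leq C(8\sqrt Z+|x|)+7\sqrt{Z/\tau}$. As $\tau\leq1$, the lemma follows. \finp

\section{Estimates at a single scale}
\label{section3}
In this section we consider flows whose speed is at most of order $R$ near the origin and grows at most linearly. The parameter $\delta\in(0,1)$ below is fixed in proposition \ref{prop:density} and depends only on $\gamma$.

\begin{definition}
\label{def:tame}
Let $R\geq\max(2,\Gamma)$. A flow of period $L\geq R$ is \emph{$R$-tame} if, for all $t\in[-1,0]$ and $x\in\R^{2}$,
\begin{equation}
\|\omega(t)\|_{L^{1}(\T_{L})}\leq\Gamma,\qquad\int_{B(x,1)}h(t,y)\,dy\leq R^{-22},
\label{tame1}
\end{equation}
\begin{equation}
|u(t,x)|+\delta\sqrt{h(t,x)}\leq R+|x|.
\label{tame2}
\end{equation}
\end{definition}
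For such a flow the force in (\ref{equ}) satisfies $|b|\leq L^{-2}\Gamma(R+L)\leq2$.

\subsection{Damping of the density}
\begin{proposition}
\label{prop:density}
One can choose $\delta\in(0,1)$, depending only on $\gamma$, so that every $R$-tame flow with $R\geq1/\delta$ satisfies
$$\delta\sqrt{h(0,0)}\leq\frac R8.$$
\end{proposition}
{\bf Proof:} Let $T_{0}=200/\alpha$, and assume $\delta\leq\frac14$, $2\delta T_{0}<1$ and $T_{0}+1\leq\delta^{-2}$. We pass to the frame $(0,0,0,\delta^{2}/R^{2})$ and drop the tildes. On $[-T_{0}-1,0]\times B_{4}$ we now have
$$|u|\leq2\delta,\qquad h\leq4,\qquad|b|\leq2,\qquad\int_{B(x,1)}h\,dy\leq\delta,$$
and we must prove $h(0,0)\leq1/64$.

The interior estimates for the linear parabolic equation (\ref{equ}) give
\begin{equation}
\|\n u\|_{L^{4}([-T_{0},0]\times B_{2})}\leq C,
\label{L4}
\end{equation}
with $C$ independent of $\delta$. Indeed, the local energy inequality bounds $\n u$, and so $u\cdot\n u$, in $L^{2}$ on an intermediate cylinder. One then cuts off and uses that, in two space dimensions, $\n(\p_{t}-\D)^{-1}$ maps $L^{2}_{t,x}$ to $L^{4}_{t,x}$, while $\n^{2}(\p_{t}-\D)^{-1}$ is bounded on $L^{4}_{t,x}$.

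We may assume $h(0,0)>0$. The particle path through $(0,0)$ stays in $B_{1}$ for $t\in[-T_{0},0]$, and $h>0$ along it by (\ref{eqh}). From (\ref{chi}) and (\ref{equ}),
$$\p_{t}\chi=\dv u-h-\eta*(\dv u-h)-G*\dv(u\cdot\n u).$$
Adding (\ref{eqh}) divided by $\alpha h$ cancels the term $\dv u$:
$$(\p_{t}+u\cdot\n)\big(\alpha^{-1}\ln h+\chi\big)=-h+F,$$
$$F=\eta*(h-\dv u)-G*\dv(u\cdot\n u)+u\cdot(\n G*\dv u).$$
Since $\n G\in L^{4/3}$, we have $|F|\leq C\delta(1+\|\n u(t)\|_{L^{4}(B_{2})})$ and $|\chi|\leq2\delta$ on $B_{1}$. Along the path set $\zeta(t)=\alpha(\chi-\int_{0}^{t}F)$. By (\ref{L4}), $|\zeta|\leq C\delta$ with $C$ independent of $\delta$, and we fix $\delta$ so small that $|\zeta|\leq\frac12$. Now $(\ln h+\zeta)'=-\alpha h$, that is $(e^{-\zeta}/h)'=\alpha e^{-\zeta}$. Integrating over $[-T_{0},0]$ gives $h(0,0)\leq e/(\alpha T_{0})=e/200<1/64$. \finp

From now on $\delta$ is fixed, so constants may depend on it.

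\subsection{A linear Fokker--Planck equation with convection}
Given an $R$-tame flow, we solve on $[0,1]\times\R^{2}$ the adjoint problem
\begin{equation}
\p_{s}\sigma=\D\sigma+\dv\big(\sigma\,u(-s,\cdot)\big),\qquad\sigma_{|s=0}=\sigma_{0},
\label{FP}
\end{equation}
where $\sigma_{0}$ is a centered Gaussian probability density with $\int|x|^{2}\sigma_{0}\,dx\leq1$. The drift is smooth and periodic. Hence $\sigma(s)$ is a positive probability density which decays rapidly with all its derivatives, and the integrations by parts below are justified. We write
$$\av{f}(s)=\int_{\R^{2}}f(-s,x)\,\sigma(s,x)\,dx,\qquad I(s)=\int_{\R^{2}}\frac{|\n\sigma|^{2}}{\sigma}\,dx,\qquad w(x)=R+|x|.$$
The basic identity is
\begin{equation}
\frac{d}{ds}\av{f}=-\av{\p_{t}f+u\cdot\n f-\D f}.
\label{dual}
\end{equation}
For a general drift of size $R$, the Fisher information $I$ can be of order $R^{2}$. Here the drift solves (\ref{equ}), and this saves a factor $R$.

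\begin{proposition}
\label{prop:fisher}
For every $R$-tame flow, with constants independent of $\sigma_{0}$,
\begin{equation}
\av{w^{p}}\lesssim R^{p}\quad(1\leq p\leq11),\qquad\av{w^{2}h^{2}}\lesssim(1+I)^{1/4},
\label{moments}
\end{equation}
and
\begin{equation}
\int_{0}^{1}(1+I)^{\theta}ds\lesssim R^{\theta}\qquad\mbox{for }0<\theta\leq\tfrac58.
\label{fisher}
\end{equation}
\end{proposition}
{\bf Proof:} The function $f=(R^{2}+|x|^{2})^{p/2}$ satisfies $|u\cdot\n f|+|\D f|\lesssim f$. So (\ref{dual}) and Gronwall's lemma give the first bound in (\ref{moments}).

Next we divide $\R^{2}$ into unit squares $q$. By (\ref{tame1}) and the embedding $W^{1,1}(q)\subset L^{2}(q)$,
$$\av{h^{1/2}}\leq\sum_{q}\|h\|_{L^{1}(q)}^{1/2}\|\sigma\|_{L^{2}(q)}\lesssim R^{-11}\int(\sigma+|\n\sigma|)\,dx\lesssim R^{-11}(1+I)^{1/2}.$$
Since $h\lesssim w^{2}$, it follows that
$$\av{w^{2}h^{2}}\leq\av{h^{1/2}}^{1/2}\av{w^{4}h^{7/2}}^{1/2}\lesssim R^{-11/2}(1+I)^{1/4}\av{w^{11}}^{1/2}\lesssim(1+I)^{1/4}.$$

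To prove (\ref{fisher}) we introduce the finite quantities
$$J=\int_{0}^{1}\sqrt s\,(1+I)\,ds\geq\frac23,\qquad D=\int_{0}^{1}\av{|\n u|^{2}}\,ds.$$
For $\theta\leq\frac58$ we have $\frac{\theta}{2(1-\theta)}\leq\frac56$, so H\"older's inequality gives
\begin{equation}
\int_{0}^{1}(1+I)^{\theta}ds\lesssim J^{\theta}.
\label{holder}
\end{equation}
It therefore suffices to show that $J\lesssim R$.

We first take $f=\frac12|u|^{2}$ in (\ref{dual}) and use (\ref{equ}):
$$\frac12\frac{d}{ds}\av{|u|^{2}}=\av{|\n u|^{2}}-\av{u\cdot b}-\int h\,(u\cdot\n\sigma+\sigma\dv u)\,dx.$$
By (\ref{moments}), the last integral is at most $C(1+I)^{5/8}+C(1+I)^{1/8}\av{|\n u|^{2}}^{1/2}$ in absolute value. Integrating in $s$ and using (\ref{holder}) and Young's inequality, we get
\begin{equation}
D\lesssim R^{2}+J^{5/8}.
\label{estD}
\end{equation}

We then consider the entropy $H=\int\sigma\ln\sigma\,dx$, which satisfies $H'=-I+\av{\dv u}$. Comparison with a Gaussian of the same second moment gives
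$$-H(1)\leq\ln\big(\pi e\av{|x|^{2}}(1)\big)\leq C\ln R.$$
By the inequalities of Jensen and Sobolev,
$$H\leq\ln\int\sigma^{2}dx\leq\ln\|\n\sigma\|_{L^{1}}^{2}\leq\ln I\leq\ln\frac1s+sI.$$
Hence
$$
\begin{aligned}
\int_{0}^{1}\sqrt s\,I\,ds&=-H(1)+\int_{0}^{1}\frac{H}{2\sqrt s}\,ds+\int_{0}^{1}\sqrt s\,\av{\dv u}\,ds\\
&\leq C\ln R+\frac12\int_{0}^{1}\sqrt s\,I\,ds+\sqrt{2D}.
\end{aligned}
$$
With (\ref{estD}) this gives $J\lesssim R+J^{5/16}$, and so $J\lesssim R$. \finp

\subsection{An approximate Hopf--Lax formula}
\begin{proposition}
\label{prop:approx}
There is $C_{1}$, depending only on $\gamma$, such that every $R$-tame flow satisfies, with $E=C_{1}\Gamma R^{3/2}$:
\begin{align}
\phi(0,0)&\leq\phi(-1,y)+\frac12|y|^{2}+E&&\mbox{for }|y|\leq R,\label{upper}\\
Q_{1}\phi(-1)(z)&\leq\phi(0,0)+u(0,0)\cdot z+\frac12|z|^{2}+E&&\mbox{for }|z|\leq R.\label{lower}
\end{align}
\end{proposition}
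{\bf Proof:} In the integrals over $\T_{L}$ we let $y$ range over the period square centered at $x$. Then $d(x-y)=|x-y|$, and (\ref{tame2}) gives
\begin{equation}
|u(y)|\leq w(x)+|x-y|.
\label{far}
\end{equation}

We start with (\ref{upper}). Let $\phi_{\eta}=\eta*\phi$ and $u_{\eta}=\eta*u$. By (\ref{kernel}), $|\eta*K_{L}|\lesssim(1+d)^{-1}$. We mollify (\ref{hodge}) and (\ref{eqphi}), and we use (\ref{far}), $h\geq0$ and Jensen's inequality. For $|x|\leq R$ this gives
$$|\n\phi_{\eta}-u_{\eta}|\lesssim\Gamma,\qquad\p_{t}\phi_{\eta}\leq-\frac12|u_{\eta}|^{2}+C\Gamma R.$$
Therefore, for $|y|\leq R$ and $t\in[-1,0]$,
$$\frac{d}{dt}\phi_{\eta}(t,-ty)\leq-\frac12|u_{\eta}|^{2}+|y||u_{\eta}|+C\Gamma R\leq\frac12|y|^{2}+C\Gamma R.$$
By (\ref{chi}), $|\phi-\phi_{\eta}|\leq3R$ at both ends of this segment. This proves (\ref{upper}).

For (\ref{lower}) we use the solution of (\ref{FP}). By (\ref{dual}) and (\ref{action}),
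\begin{equation}
\av{\phi}(1)+\frac12\int_{0}^{1}\av{|u|^{2}}\,ds=\av{\phi}(0)+\int_{0}^{1}\av{h+{\cal C}}\,ds.
\label{repr}
\end{equation}
Proposition \ref{prop:fisher} gives $\int_{0}^{1}\av{h}\,ds\leq R^{-1}\int_{0}^{1}\av{w^{2}h^{2}}^{1/2}ds\lesssim1$. For the vorticity term, (\ref{kernel}) and (\ref{far}) yield
$$|{\cal C}(x)|\lesssim\Gamma+w(x)\int_{\T_{L}}\frac{|\omega(y)|}{d(x-y)}\,dy.$$
Let $V$ be the $L\Z^{2}$-periodization of the field $(1-|x|)_{+}\,x/|x|$. Then $|V|\leq1$ and $1/d\leq\dv V+2$. Integrating by parts, we obtain for every $y$
$$\int\frac{w\sigma}{d(x-y)}\,dx\leq\int|\n(w\sigma)|\,dx+2\av{w}\lesssim R\,(1+I)^{1/2}.$$
By (\ref{fisher}) we conclude that
\begin{equation}
\int_{0}^{1}\av{|{\cal C}|}\,ds\lesssim\Gamma R^{3/2}.
\label{estC}
\end{equation}

It remains to estimate the first two moments of $\sigma(1)$. The function $m=\av{|x|^{2}}$ satisfies $m'=4-2\av{x\cdot u}$, so $(\sqrt{1+m})'\leq2+\av{|u|^{2}}^{1/2}$. Integrating, squaring and using $\av{|u|^{2}}\lesssim R^{2}$, we find
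\begin{equation}
\av{|x|^{2}}(1)\leq\int_{0}^{1}\av{|u|^{2}}\,ds+CR.
\label{second}
\end{equation}
Moreover $\av{x}'=-\av{u}$ and $\av{u}'=-\int h\n\sigma\,dx-b$, where
$$\int_{0}^{1}\!\!\int h|\n\sigma|\,dx\,ds\lesssim R^{-1}\int_{0}^{1}(1+I)^{5/8}ds\lesssim1.$$
Since $\av{x}(0)=0$, it follows that
\begin{equation}
|\av{x}(1)+\av{u}(0)|\lesssim1.
\label{first}
\end{equation}
A minimum is at most an average. Thus (\ref{repr})--(\ref{first}) give, for $|z|\leq R$,
$$Q_{1}\phi(-1)(z)\leq\av{\phi+\tfrac12|z-x|^{2}}(1)\leq\av{\phi}(0)+\av{u}(0)\cdot z+\frac12|z|^{2}+C\Gamma R^{3/2}.$$
Letting $\sigma_{0}$ tend to the Dirac mass at the origin, we obtain (\ref{lower}). \finp

\section{The proof of theorem \ref{theo1}}
\label{section4}
\subsection{Uniform bounds in the absence of concentration}
By proposition \ref{prop:local} of the appendix, (\ref{sysh}) has a unique maximal smooth solution, defined on an interval $[0,T^{*})$. All our results follow from the next statement.

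\begin{proposition}
\label{prop:main}
For every $\gamma>1$ there is $c_{\gamma}>0$ with the following property. Assume that, for some $r>0$,
\begin{equation}
\int_{B(x,r)}h(t,y)\,dy\leq\e:=c_{\gamma}\Gamma^{-44}\qquad\mbox{for all }t<T^{*}\mbox{ and all }x.
\label{noconc}
\end{equation}
Then $T^{*}=\infty$ and (\ref{unif}) holds.
\end{proposition}
The proof occupies the rest of this subsection. We work with the flow $(h,u,\phi)$ of period $1$ associated with the solution in section \ref{section2}. In particular $u$ has mean zero and $\phi$ is periodic.

\subsubsection*{Choice of the constants}
Let $A\geq48C_{0}$ be an integer, where $C_{0}$ comes from lemma \ref{lem:slope}, and let $n=8A^{2}$. We take $R=C_{2}\Gamma^{2}$ and $Z=(R/A)^{2}$. Here $C_{2}\geq\max(2,1/\delta)$ depends only on $\gamma$ and is so large that
\begin{equation}
E=C_{1}\Gamma R^{3/2}\leq\frac{R^{2}}{16A^{4}}=\frac{Z}{2n}.
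\label{choice}
\end{equation}
We set $c_{\gamma}=C_{2}^{-22}$, so that $\e=R^{-22}$.

For $\tau_{0}>0$ and $T<T^{*}$ we measure the error in the Hopf--Lax formula by
$${\cal Z}(T)=\sup\big\{\|Q_{\tau}\phi(t)-Q_{\tau+s}\phi(t-s)\|_{L^{\infty}}:\ 0\leq s\leq\tau\leq\tau_{0},\ s\leq t\leq T\big\}.$$
On compact time intervals the map $(\tau,t)\mapsto Q_{\tau}\phi(t)$ is Lipschitz with values in $L^{\infty}$, with constants $\frac12\|\n\phi\|_{L^{\infty}}^{2}$ and $\|\p_{t}\phi\|_{L^{\infty}}$. Hence ${\cal Z}$ is continuous, and we can fix $\tau_{0}$ so small that
\begin{equation}
2\tau_{0}<T^{*},\qquad\sqrt{\tau_{0}}\leq\min(r,1/R),\qquad{\cal Z}(2\tau_{0})\leq Z/2.
\label{tau0}
\end{equation}
Seen in any frame with time scale $\tau\leq\tau_{0}$, the flow has period at least $R$. It also satisfies (\ref{tame1}), by (\ref{vort}) and (\ref{noconc}). To show that it is $R$-tame we therefore only have to check (\ref{tame2}).

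Completing the square shows that, in the frame $(t_{0},x_{0},k,\tau)$,
\begin{equation}
\begin{aligned}
Q_{s}\tilde\phi(t)(x)={}&Q_{\tau s}\phi(t_{0}+\tau t)\big(x_{0}+\tau(t+s)k+\sqrt\tau\,x\big)\\
&-\sqrt\tau\,k\cdot x-\frac\tau2|k|^{2}(t+s).
\end{aligned}
\label{cov}
\end{equation}
The shift and the last term depend on $t$ and $s$ only through $t+s$. The differences which define ${\cal Z}$ are thus invariant under changes of frame, with $\tau_{0}$ replaced by $\tau_{0}/\tau$.

\subsubsection*{The velocity near a contact point}
\begin{proposition}
\label{prop:contact}
Assume ${\cal Z}(T)\leq Z$. Let $t_{0}\in[\tau_{0},T]$ and $0<\tau\leq\tau_{0}$, and let $(x_{0},k)$ be a $\tau$-contact of $\phi(t_{0})$. Then, in the frame $(t_{0},x_{0},k,\tau)$,
\begin{equation}
|\tilde u(t,x)|+\delta\sqrt{\tilde h(t,x)}\leq A^{2}\big(\sqrt{8Z}+|x|\big)
\label{contact}
\end{equation}
for all $x\in\R^{2}$ and all $|t|\leq\frac18$ with $t_{0}+\tau t\leq T$. Moreover, for $0<s\leq\tau/n$ the flow is $R$-tame in the frame $(t_{0},x_{0},k,s)$, and also in the frame $(t_{0}+s,x_{0}+sk,k,s)$ if $t_{0}+s\leq T$.
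\end{proposition}
{\bf Proof:} We pass to the frame $(t_{0},x_{0},k,\tau)$, drop the tildes, and set $T'=(T-t_{0})/\tau$. The flow is defined on $[-1,T']$ and $(0,0)$ is a $1$-contact of $\phi(0)$. By (\ref{cov}), lemma \ref{lem:slope} applies.

For $-\frac14<t\leq\min(\frac18,T')$ and $x\in\R^{2}$ we define
$$N=|u|+\delta\sqrt h,\qquad W=\sqrt{\frac{Z}{t+\frac14}}+|x|,\qquad M=\sup\frac NW.$$
Estimate (\ref{contact}) follows if $M<A^{2}$, so we suppose $M\geq A^{2}$. Since $N$ is bounded, the supremum is attained at some point $(t_{*},x_{*})$. Let $N_{*}$ and $W_{*}$ be the values there, and let $\tau_{*}=(R/2N_{*})^{2}$. As $N_{*}=MW_{*}$ and $R=A\sqrt Z$,
\begin{equation}
\sqrt{\tau_{*}}\,W_{*}=\frac{R}{2M},\qquad\tau_{*}\leq\frac{A^{2}}{4M^{2}}\Big(t_{*}+\frac14\Big)\leq\frac{t_{*}+\frac14}{4M}.
\label{taustar}
\end{equation}
In particular $M\tau_{*}\leq1$, and $W(t,x)\leq\sqrt2\,W_{*}+|x-x_{*}|$ for $t\in[t_{*}-\tau_{*},t_{*}]$.

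Let $(\hat h,\hat u,\hat\phi)$ be the flow seen in the further frame $(t_{*},x_{*},0,\tau_{*})$. On $[-1,0]\times\R^{2}$,
$$|\hat u|+\delta\sqrt{\hat h}\leq\sqrt{\tau_{*}}\,M\big(\sqrt2\,W_{*}+\sqrt{\tau_{*}}\,|x|\big)\leq R+|x|,$$
so this flow is $R$-tame. At the origin the left-hand side equals $R/2$. By proposition \ref{prop:density}, the vector $v=\hat u(0,0)$ therefore satisfies
$$\frac{3R}8\leq|v|\leq\frac R2.$$

On the other hand, we apply lemma \ref{lem:slope} at time $t_{*}-\tau_{*}$ with parameter $\tau_{*}$. Together with (\ref{taustar}) it gives, for $|x|\leq R$,
$$S_{1}\hat\phi(-1)(x)\leq C_{0}\big(\sqrt Z+\sqrt{\tau_{*}}\,|x_{*}|+\tau_{*}|x|\big)\leq\frac{3C_{0}R}{A}\leq\frac R{16}.$$
Thus $f=Q_{1}\hat\phi(-1)$ is $\frac R{16}$-Lipschitz on $B_{R}$, and the minimizers for $f(0)$ lie in $B_{R}$. Inequality (\ref{upper}) then gives $\hat\phi(0,0)\leq f(0)+E$. Inequality (\ref{lower}) with $z=-v$ gives
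$$f(0)-\frac R{16}|v|\leq f(-v)\leq f(0)-\frac12|v|^{2}+2E.$$
Hence $2E\geq\frac{3R}8\cdot\frac R8$, which contradicts (\ref{choice}). This proves (\ref{contact}).

The last two frames of the statement are obtained from the present one by rescaling with the time scale $\lambda=s/\tau\leq1/(8A^{2})$, around $(0,0)$ and $(\lambda,0)$ respectively. The right-hand side of (\ref{contact}) becomes $A^{2}\sqrt{8Z\lambda}+A^{2}\lambda|x|\leq R+|x|$, which is (\ref{tame2}). \finp

\subsubsection*{The bootstrap argument}
We claim that
\begin{equation}
{\cal Z}(T)\leq Z\quad\Longrightarrow\quad{\cal Z}(T)\leq Z/2.
\label{boot}
\end{equation}
By (\ref{tau0}) it suffices to consider $2\tau_{0}\leq t\leq T$ and $0<s\leq\tau\leq\tau_{0}$. We set $s'=s/n$ and, for $0\leq j\leq n$,
$$t_{j}=t-js'\geq\tau_{0},\qquad\theta_{j}=\tau+js'\geq\tau,\qquad f_{j}=Q_{\theta_{j}}\phi(t_{j}).$$
We fix $x$ and $j<n$, and we compare $f_{j}(x)$ with $f_{j+1}(x)$.

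First let $y$ be a minimizer for $f_{j}(x)$, and write $x=y+\theta_{j}k$. Then $(y,k)$ is a $\tau$-contact of $\phi(t_{j})$. By proposition \ref{prop:contact} the flow is $R$-tame in the frame $(t_{j},y,k,s')$. In view of (\ref{cov}), inequality (\ref{lower}) with $z=0$ reads $Q_{s'}\phi(t_{j+1})(y)\leq\phi(t_{j},y)+E$. By the semigroup property,
$$f_{j+1}(x)\leq Q_{s'}\phi(t_{j+1})(y)+\frac{|x-y|^{2}}{2\theta_{j}}\leq f_{j}(x)+E.$$

Next let $y$ be a minimizer for $f_{j+1}(x)$, and write $x=y+\theta_{j+1}k$. Then $(y,k)$ is a $\tau$-contact of $\phi(t_{j+1})$, so the flow is $R$-tame in the frame $(t_{j},y+s'k,k,s')$. Inequality (\ref{upper}) at the origin reads
$$\phi(t_{j},y+s'k)\leq\phi(t_{j+1},y)+\frac{s'}2|k|^{2}+E.$$
Consequently
$$f_{j}(x)\leq\phi(t_{j},y+s'k)+\frac{\theta_{j}}2|k|^{2}\leq f_{j+1}(x)+E.$$

Summing over $j$ and using (\ref{choice}), we get $\|f_{0}-f_{n}\|_{L^{\infty}}\leq nE\leq Z/2$. This proves (\ref{boot}). Since ${\cal Z}$ is continuous and ${\cal Z}(2\tau_{0})\leq Z/2$, we conclude that ${\cal Z}(T)\leq Z/2$ for all $T<T^{*}$.

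\subsubsection*{End of the proof of proposition \ref{prop:main}}
Let $\tau_{0}\leq t<T^{*}$, and let $x_{0}$ be a minimum point of the periodic function $\phi(t)$. Then $(x_{0},0)$ is a $\tau_{0}$-contact of $\phi(t)$. By (\ref{contact}) and periodicity,
$$\big\||u(t)|+\delta\sqrt{h(t)}\big\|_{L^{\infty}}\leq A^{2}\Big(\sqrt{\frac{8Z}{\tau_{0}}}+\frac1{\tau_{0}}\Big).$$
This bound does not depend on $t$, and the solution is smooth on $[0,\tau_{0}]$. In the original variables, $h$ and $u-\bar u$ are therefore bounded on $[0,T^{*})\times\T^{2}$. By (\ref{vort}), $\bar u$ is bounded on bounded time intervals. Proposition \ref{prop:local} then gives $T^{*}=\infty$, and (\ref{unif}) follows. \finp

\subsection{Proof of the global existence}
Integrating the first equation of (\ref{sysh}) along particle paths shows that $\rho$, multiplied by the Jacobian of the flow map, is constant in time. Hence the mass is conserved, and $\rho$ stays positive if $\rho_{0}>0$.

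If $1<\gamma<2$, H\"older's inequality gives, for $r\leq\frac12$,
$$\int_{B(x,r)}h(t,y)\,dy\leq(\pi r^{2})^{2-\gamma}\,\|h_{0}\|_{L^{1/(\gamma-1)}(\T^{2})}.$$
So (\ref{noconc}) holds when $r$ is small enough. If $\gamma=2$, the integral of $h$ over $\T^{2}$ is conserved, and (\ref{noconc}) holds with $r=\frac12$ provided we take for $c$ the constant $c_{\gamma}$ with $\gamma=2$. In both cases proposition \ref{prop:main} applies. Uniqueness is part of proposition \ref{prop:local}, and theorem \ref{theo1} is proved. \finp

\subsection{Proof of theorem \ref{theo2}}
Suppose that the conclusion fails for some $r>0$. Then the inequality in (\ref{noconc}) holds on an interval $[t_{1},T^{*})$. Since $h$ is bounded on $[0,t_{1}]\times\T^{2}$, it holds on all of $[0,T^{*})$ after decreasing $r$. Proposition \ref{prop:main} gives $T^{*}=\infty$, a contradiction. \finp

\subsection{Proof of corollary \ref{cor1}}
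A bound on $\int\rho^{\gamma}dx$ is a bound on $h$ in $L^{\gamma/(\gamma-1)}$. For $\gamma=2$, a bound on $\int\rho\ln(1+\rho)\,dx$ is a bound on $h$ in $L\ln L$. In either case the family $(h(t))_{t<T^{*}}$ is uniformly integrable. By theorem \ref{theo2} this is impossible if $T^{*}<\infty$. \finp

\section{Appendix}
We give here the local theory used in section \ref{section4}. The arguments are standard; see \cite{LPZ} for local existence in the whole plane.

\begin{proposition}
\label{prop:local}
Let $\gamma>1$ and $h_{0},u_{0}\in C^{\infty}(\T^{2})$ with $h_{0}\geq0$. Then (\ref{sysh}) has a unique maximal solution $(h,u)\in C^{\infty}([0,T^{*})\times\T^{2})$, and $h\geq0$. If $T^{*}<\infty$, then $\|h(t)\|_{L^{\infty}}+\|u(t)\|_{L^{\infty}}$ is unbounded on $[0,T^{*})$.
\end{proposition}
{\bf Proof:} Let $m\geq3$ and $|\beta|\leq m$. After applying $\p^{\beta}$ to the equation for $h$, all terms other than $(\p_{t}+u\cdot\n)\p^{\beta}h$ are products of a derivative of $\n u$ and a derivative of $h$, of total order $|\beta|$. By the Gagliardo--Nirenberg inequalities their $L^{2}$ norm is at most
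$$C_{m}\big(\|\n u\|_{L^{\infty}}\|h\|_{H^{m}}+\|h\|_{L^{\infty}}\|\n u\|_{H^{m}}\big).$$
In the equation for $u$ we treat the convection in the same way and integrate the pressure term by parts. The viscosity absorbs the factors $\|\n u\|_{H^{m}}$, and we obtain
\begin{equation}
\frac{d}{dt}\|(h,u)\|_{H^{m}}^{2}+\|\n u\|_{H^{m}}^{2}\leq C_{m}\big(1+\|h\|_{L^{\infty}}^{2}+\|\n u\|_{L^{\infty}}\big)\|(h,u)\|_{H^{m}}^{2}.
\label{Hm}
\end{equation}
This estimate does not use the sign of $h$, and it holds for the Fourier--Galerkin approximations. It yields a smooth solution on a time interval depending only on the $H^{3}$ norm of the data. The analogous $L^{2}$ estimate for the difference of two solutions gives uniqueness, and the sign of $h$ is preserved along particle paths. By (\ref{Hm}), the solution can be continued as long as $h$ and $\n u$ stay bounded.

Assume now that $T^{*}<\infty$ and that $h$ and $u$ are bounded. The constants below may depend on these bounds, on $T^{*}$ and on the data. Set $Y(t)=e+\sup_{s\leq t}\|\n h(s)\|_{L^{4}}^{4}$. For $s\leq t$ and $0<\tau\leq T^{*}$,
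$$\|\n^{2}e^{\tau\D}h(s)\|_{L^{\infty}}\leq C\min\big(\tau^{-1},\,Y(t)^{1/4}\tau^{-3/4}\big).$$
Splitting the time integral at $\tau=1/Y(t)$ in Duhamel's formula, we get
$$\|\n u(t)\|_{L^{\infty}}\leq C\ln Y(t)+C\int_{0}^{t}(t-s)^{-1/2}\|\n u(s)\|_{L^{\infty}}ds.$$
As $Y$ is nondecreasing, Gronwall's lemma gives $\|\n u(t)\|_{L^{\infty}}\leq C\ln Y(t)$. Maximal $L^{4}$ regularity for the heat equation then yields
$$\int_{0}^{t}\|\n^{2}u\|_{L^{4}}^{4}\,ds\leq C+C\int_{0}^{t}Y\,ds.$$
Finally, differentiating the equation for $h$ gives
$$\frac{d}{dt}\|\n h\|_{L^{4}}^{4}\leq C\big(1+\|\n u\|_{L^{\infty}}\big)\|\n h\|_{L^{4}}^{4}+C\|\n^{2}u\|_{L^{4}}^{4}.$$
Thus $Y(t)\leq C+C\int_{0}^{t}Y\ln Y\,ds$, and $Y$ is bounded on $[0,T^{*})$. So is $\|\n u\|_{L^{\infty}}$, which contradicts the maximality of $T^{*}$. \finp

\end{document}
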